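\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

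\title[Instability of multi-mode water waves]{Small-amplitude standing, short-crested and quasi-periodic gravity water waves are unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that small, spatially periodic gravity water waves carried by finitely many Fourier modes are exponentially unstable for the linearized three-dimensional equations, in finite and infinite depth. This covers standing waves, doubly periodic traveling waves and time quasi-periodic waves. The growth rate is of the order of the squared amplitude.

\medskip
\noindent{\bf Keywords:} gravity water waves; standing waves; short-crested waves; linear instability; Krein signature; wave action.

\noindent{\bf 2020 MSC:} 76B15, 35B35, 35B15, 37K45, 35Q35.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability of the gravity water waves that are not Stokes waves. Background on the equations can be found in \cite{Lannes}.

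Many such waves have been constructed by small-divisor methods. They include standing waves in finite and infinite depth \cite{PT,IPT}, doubly periodic (short-crested) traveling waves \cite{IP1,IP2}, and time quasi-periodic waves \cite{BBHM,FG}. The waves of \cite{BBHM} are moreover linearly stable under perturbations that share their period and symmetry. In the open sea, formal expansions and numerical computations have long predicted that standing and short-crested waves are unstable \cite{Okamura,MR,IK,BSKI,BL}.

Rigorous instability results for periodic gravity waves concern, to our knowledge, only planar waves of permanent form. For Stokes waves they cover the Benjamin--Feir instability \cite{BM,NS,BMV}, high-frequency instabilities \cite{HY,BCMV} and three-dimensional instabilities \cite{CNS,JRSY,BMR}. Recent work treats constant vorticity \cite{HHY} and Wilton ripples \cite{HMPS}. All these proofs perturb an isolated eigenvalue of a Bloch operator. For the waves listed above this approach is not directly available. The linearized equations are either non-autonomous, with unperturbed frequencies that are dense modulo those of the wave, or autonomous with a generator that is not elliptic.

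Here is an informal version of our result. The precise statement is Theorem~\ref{th:final}.

\begin{theorem}\label{th:main}
In finite or infinite depth, a sufficiently small spatially periodic gravity wave that stays close for all times to a nonzero superposition of finitely many plane waves is linearly exponentially unstable under three-dimensional perturbations.
\end{theorem}

Let us comment on the statement.
\begin{enumerate}
\item At amplitude $\eps$ we find a finite-energy perturbation that grows at least like $e^{\gamma_0\eps^2t}$ for all $t\geq0$.
\item For standing waves the growth comes from a Floquet multiplier, and for short-crested waves from a Bloch eigenvalue. See Corollary~\ref{c:floquet}.
\item No Diophantine condition is imposed, and the modes of the wave may resonate with one another. We need the wave only up to an error $o(\eps)$.
\item The perturbation is oblique and not co-periodic, so there is no conflict with \cite{BBHM}.
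\end{enumerate}

Our starting point is the idea of Jiao, Rodrigues, Sun and Yang \cite{JRSY}. They use the transverse wave number to follow a curve of collisions between two modes of opposite Krein signature whose harmonics differ by two. Along this curve instability is decided by a second-order index, which they prove to be nonzero. The curve is an arc of the figure-eight of Phillips \cite{Phillips}; see also \cite{Zakharov}. We apply this idea to the shortest plane wave in the superposition, and two further steps are needed.

First, the other plane waves must not interfere. By following the whole figure-eight we show that, at all but countably many of its points, they only shift frequencies or produce a mirror copy of the collision. The shifts can be compensated by moving the Bloch parameter.

Second, the resulting two-mode system describes the solution only for a limited time. Its errors feed high frequencies, which could in principle grow and later cancel the unstable mode. To exclude this we construct a wave action, a positive quadratic form that is conserved up to the colliding modes and a rate $o(\eps^2)$. It comes from an approximate solution of an operator Riccati equation. Such approximate solutions are familiar from quantum field theory on curved spacetimes \cite{GW}, and they are related to the block-decoupling steps of \cite{AB,BBHM}. A Lyapunov--Chetaev argument then gives growth for all times.

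In finite depth we quote the non-vanishing of the index from \cite{JRSY}, where its proof is computer-assisted. In infinite depth we check it by hand.

We leave three questions open: nonlinear instability, instability of all small planar standing waves under planar perturbations, and the effect of surface tension.

Section~\ref{s:prelim} sets up the problem. Section~\ref{s:zero} classifies the resonances at zero amplitude. Section~\ref{s:index} introduces the index and the reduced system, Section~\ref{s:action} constructs the wave action, and Section~\ref{s:end} concludes.

\section{Preliminary background}\label{s:prelim}

\subsection{The water wave equations}

We set gravity to $1$ and denote the depth by $h\in(0,\infty]$. The elevation $\eta$ and the surface potential $\psi$ are functions of $(t,x)\in\R\times\R^2$. The pair $U=(\eta,\psi)$ solves
\begin{equation}\label{ww}
\partial_t\eta=G\psi,\qquad
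\partial_t\psi=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
\end{equation}
where $G=G[\eta]$ is the Dirichlet--Neumann operator. We consider solutions that are periodic with respect to a lattice $\Lambda\subset\R^2$, with dual lattice $\Lambda^*$. This includes periodic solutions that depend on one space variable. We take $\eta$ of zero mean, which fixes $h$, and $\psi$ modulo constants. The right-hand side of \eqref{ww} is then analytic in $U$ near $0$, from $H^{s+1}$ to $H^s$, for $s$ large \cite[Chapter 3 and Appendix A]{Lannes}.

Set
\[
B=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\quad V=\nabla\psi-B\nabla\eta,\quad a=1+\partial_tB+V\cdot\nabla B,\quad T=V\cdot\nabla ,
\]
so that $T^*=-\dv(V\,\cdot)$. By \eqref{ww}, $a$ is a function of $U(t)$. We write a perturbation $(\dot\eta,\dot\psi)$ in terms of the good unknown $u=(\zeta,\phi)=(\dot\eta,\dot\psi-B\dot\eta)$. The linearized equations are
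\begin{equation}\label{lin}
\partial_tu=L[U]u,\qquad L[U]=\begin{pmatrix}T^*&G\\-a&-T\end{pmatrix}.
\end{equation}
For small smooth $U$ they are well posed in $H^\mu\times H^{\mu+1/2}$, $0\leq\mu\leq3$, by the standard energy estimates \cite[Chapter 4]{Lannes}. This holds on $\R^2$ and on the Bloch fibers introduced below.

Inner products are linear in their second argument, and on a fiber they are averages over a period cell. The Hermitian form
\[
\fs(u,u')=i\la\zeta,\phi'\ra-i\la\phi,\zeta'\ra
\]
satisfies $\fs(Lu,u')+\fs(u,Lu')=0$, so it is conserved by \eqref{lin}.

Let $\omega(k)=\sqrt{|k|\tanh(h|k|)}$, which we also view as a function of $|k|$ and as a Fourier multiplier. On $(0,\infty)$ one has $\omega'>0$ and $\omega''<0$ (see \cite[Lemma 3.2]{JRSY}), and $\omega'(0^+)=\sqrt h\in(0,\infty]$. For $k\neq0$ and $\sigma=\pm$, the \emph{mode}
\[
e^\sigma_k=\frac{e^{ik\cdot x}}{\sqrt{2\omega(k)}}\begin{pmatrix}i\sigma\omega(k)\\1\end{pmatrix}
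\]
is an eigenvector of $L_0:=L[0]$ for the eigenvalue $-i\sigma\omega(k)$. We call $\sigma\omega(k)$ its frequency. Distinct modes are $\fs$-orthogonal, and $\fs(e_k^\sigma,e_k^\sigma)=\sigma$ is the Krein signature.

\begin{lemma}\label{l:three}
If $k$, $k'$ and $k+k'$ have length at least $b>0$, then
\[
|\omega(k)\pm\omega(k')\pm\omega(k+k')|\geq2\omega(b)-\omega(2b)>0 .
\]
\end{lemma}

\begin{proof}
Each length is at most the sum of the other two. By concavity, $\omega(y)+\omega(y')-\omega(y+y')$ is positive and increasing in both $y>0$ and $y'>0$.
\end{proof}

\subsection{Wave profiles}

The proof consists of finitely many operations, each of which loses a fixed number of derivatives of $U$. We fix an absolute integer $s_0$ large enough to cover these losses. We do not compute it.

\begin{definition}\label{d:family}
Fix $\Lambda$, $h$, distinct nonzero vectors $k_1,\dots,k_d\in\Lambda^*$ and nonzero numbers $A_1,\dots,A_d\in\C$. Let $\eps>0$ range over a set that accumulates at $0$. A \emph{multi-mode family} is a family $(U_\eps)$ of $\Lambda$-periodic solutions of \eqref{ww}, at depths $h_\eps\to h$ (with $h_\eps=\infty$ if $h=\infty$), such that for some real numbers $\nu_j=\nu_j(\eps)$
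\begin{equation}\label{H}
\sup_{t\geq0}\Big\|U_\eps(t)-2\eps\Re\sum_{j=1}^dA_je^{-i\nu_jt}e^+_{k_j}\Big\|_{H^{s_0}}=o(\eps).
\end{equation}
\end{definition}

Stokes waves have $d=1$. The basic standing waves have $d=2$ and $k_2=-k_1$. Short-crested waves have $d=2$ with $k_1,k_2$ independent. Quasi-periodic waves have arbitrary $d$. The constructions of \cite{PT,IPT,IP1,IP2,BBHM,FG} give expansions of the form \eqref{H}, provided they are carried out at high enough Sobolev regularity. We use these papers only as a source of examples.

We order the vectors so that
\[
\kappa:=|k_1|=\max_j|k_j| .
\]
Labels $\alpha,\beta$ range over $\{\pm1,\dots,\pm d\}$. We set $k_{-j}=-k_j$, $A_{-j}=\overline{A_j}$, $\nu_{-j}=-\nu_j$, and
\[
e_\alpha=e^{\sgn\alpha}_{k_\alpha},\qquad\lambda_\alpha=\sgn(\alpha)\,\omega(k_\alpha).
\]
Objects attached to $U=U_\eps$ are computed at depth $h_\eps$. All symbols $O$ and $o$ are uniform in $t\geq0$.

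\begin{lemma}\label{l:Y}
There is a bilinear map $\cQ$, commuting with translations, such that $Y=U-\cQ(U,U)$ satisfies
\begin{equation}\label{Y}
\partial_tY=L_0Y+O(\eps^3),\qquad Y=\eps\sum_\alpha A_\alpha e^{-i\nu_\alpha t}e_\alpha+o(\eps),
\end{equation}
and $U=Y+\cQ(Y,Y)+O(\eps^3)$. These estimates hold with a fixed loss of derivatives. Moreover $\nu_j=\omega(k_j)+O(\eps^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal N_2$ be the symmetric bilinear form that gives the quadratic part of \eqref{ww}. For two modes $e,e'$ with wave vectors in $\Lambda^*$ and frequencies $\lambda,\lambda'$, set
\[
\cQ(e,e')=\big(-i(\lambda+\lambda')-L_0\big)^{-1}\mathcal N_2(e,e').
\]
By our conventions there is no output at wave vector $0$. By Lemma~\ref{l:three}, the coefficients of $\cQ$ grow at most polynomially, so $\cQ$ is bounded with a fixed loss. By construction $L_0\cQ(U,U)-2\cQ(U,L_0U)+\mathcal N_2(U,U)=0$. This gives the estimates on $Y$ and $U$.

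Let $y$ be the coordinate of $Y$ on $e_j$ and let $v=ye^{i\nu_jt}/(\eps A_j)$. Then $v=1+o(1)$ and $(\log v)'=i(\nu_j-\omega(k_j))+O(\eps^2)$. Since $\log v$ is bounded on $[0,\infty)$, the last claim follows.
\end{proof}

\subsection{Floquet--Bloch fibers}

For $q\notin\Lambda^*$, the \emph{fiber} $q$ consists of the series $\sum_{k\in q+\Lambda^*}f_ke^{ik\cdot x}$, with the usual Sobolev norms. It is preserved by \eqref{lin}. We keep $q$ at a positive distance from $\Lambda^*$, so that $\omega(k)\approx\la k\ra^{1/2}$ on the fiber, and all constants are locally uniform in $q$ and $h$. The \emph{action space} of the fiber is
\[
\cE=H^{-1/4}\times H^{1/4}.
\]

We identify an operator on the fiber with its matrix $M(k',k)$. Set $w(k',k)=\la k\ra+\la k'\ra$, and let $\cB^m_r$ be the Banach space with norm
\[
\|M\|_{m,r}=\sum_{n\in\Lambda^*}\la n\ra^r\sup_{k'-k=n}w(k',k)^{-m}|M(k',k)| .
\]
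The entries with $k'-k=n$ form the \emph{band} $n$. Peetre's inequality and the bound $\la k'\ra\lesssim\min(\la k'-k\ra,\la k''-k'\ra)\,w(k'',k)$ give the following facts.
\begin{enumerate}
\item[(B1)] For $r$ large, elements of $\cB_r^m$ map $H^{\mu+m}$ to $H^\mu$ for $|\mu|\leq4$. Orders add under products, with a finite loss in $r$.
\item[(B2)] If $m\geq0$, multiplication on either side by $M\in\cB^m_{r+m+|m'|}$ is bounded from $\cB_r^{m'}$ to $\cB_r^{m+m'}$. If also $m'\geq0$ and $r\geq m+m'$, then $M\in\cB^m_r$ suffices.
\item[(B3)] The map $X\mapsto\omega X+X\omega$ is an isomorphism from $\cB^m_r$ onto $\cB^{m+1/2}_r$.
\end{enumerate}
We write $\cB^m$ when $r$ is a fixed large number.

We say that a map $U\mapsto M[U]$ is \emph{of order $m$} if it satisfies two conditions. It is covariant under translations: $M[\tau_yU]=\tau_yM[U]\tau_{-y}$. And for each $r$ there is $s$ such that it is analytic from a neighborhood of $0$ in $H^s$ to $\cB^m_r$. Along a multi-mode family, Lemma~\ref{l:Y} then gives
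\begin{equation}\label{taylor}
M[U]=M[0]+M_1[Y]+M_2[Y,Y]+O(\eps^3)\quad\text{in }\cB^m,
\end{equation}
with $M_1$ linear and $M_2$ symmetric bilinear. By covariance, if $e,e'$ are modes with wave vectors $n,n'$, then $M_1[e]$ has only the band $n$ and $M_2[e,e']$ has only the band $n+n'$.

Define
\[
\delta M=\partial_tM-T^*M-MT,
\]
where $\partial_tU$ is given by \eqref{ww}. If $M$ is of order $m$, then $\delta M$ is of order $m+1$. We call $M$ \emph{regular of order $m$} if every $\delta^jM$, $j\geq0$, is of order $m$.

For the coefficient $a$ we use the dual convention $\delta a=\partial_ta+Ta+aT^*$. This operator is the multiplication by $\partial_ta+V\cdot\nabla a-a\dv V$, so every $\delta^ja$ is of order $0$. The Leibniz rule holds in the form
\begin{equation}\label{leibniz}
\delta(MaM')=(\delta M)aM'+M(\delta a)M'+Ma\,\delta M',
\end{equation}
and likewise with $\delta^ja$ in place of $a$.

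\begin{lemma}\label{l:G}
The Dirichlet--Neumann operator is regular of order $1$.
\end{lemma}

\begin{proof}
Flatten the fluid domain by $(x,z)\mapsto(x,z+\vartheta(z)\eta(x))$, where $\vartheta$ is a cutoff near $z=0$ with $\vartheta(0)=1$. Then $G=\mathcal G(P)$ for a periodic matrix field $P$, analytic in $(\eta,\nabla\eta)$ and equal to the identity when $\eta=0$. Here
\[
\la\phi',\mathcal G(P)\phi\ra=\int P\nabla\Phi\cdot\nabla\overline{\Phi'},
\]
$\Phi$ is the variational solution of $\dv(P\nabla\Phi)=0$ with trace $\phi$, and $\Phi'$ is any extension of $\phi'$. By the Lax--Milgram theorem, $\mathcal G$ is analytic near the identity, from $L^\infty$ to the bounded forms on $H^{1/2}$.

Take a curve $U(t)$ whose first $j$ derivatives at $t=0$ are those dictated by \eqref{ww}, and let $F_t$ be the flow of $V$. This flow commutes with lattice translations, so it preserves the fiber. The functions $\phi_t=\phi\circ F_t^{-1}$ solve $\partial_t\phi_t=-T\phi_t$. Hence, at $t=0$,
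\[
\la\phi',\delta^jG\,\phi\ra=\partial_t^j\la\phi_t',G\phi_t\ra=\partial_t^j\la\phi',\mathcal G(\widetilde P_t)\phi\ra,
\]
where $\widetilde P_t$ is the pull-back of $P(t)$ by $(x,z)\mapsto(F_t(x),z)$. The derivatives of $\widetilde P_t$ at $t=0$ are analytic functions of $U(0)\in H^s$ with values in $L^\infty$, for $s$ large. So $\delta^jG$ is analytic with values in the bounded forms on $H^{1/2}$. In particular its entries are $O(w(k',k))$.

Finally, $\delta^jG$ is covariant. Its band $n$ is therefore a Fourier coefficient of $y\mapsto\delta^jG[\tau_yU]$. Each additional derivative of $U$ gains a factor $\la n\ra^{-1}$, which gives analyticity in $\cB^1_r$ for every $r$.
\end{proof}

In particular \eqref{taylor} applies to $L$, and defines $L_1$ and $L_2$.

\section{The zero-amplitude spectrum}\label{s:zero}

In this section the depth is $h$.

\subsection{The curve of collisions}

The modes $e^+_{k_1+q}$ and $e^-_{-k_1+q}$ lie in the fiber $q$ and have opposite signatures. Their frequencies differ by $2\omega(\kappa)$ exactly on the curve
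\[
\cC=\{q\in\R^2:\ \omega(k_1+q)+\omega(k_1-q)=2\omega(\kappa)\}.
\]

\begin{lemma}\label{l:curve}
The set $\cC$ is the image of an analytic immersion $\tau\mapsto q(\tau)$ of $\R/2\pi\mathbb Z$. One has $q(0)=q(\pi)=0$, and $q'(0),q'(\pi)$ are independent. Moreover $\cC$ contains $\pm q_*$, where $q_*=\rho k_1/\kappa$ for some $\rho>\kappa$.
\end{lemma}

\begin{proof}
Choose axes so that $k_1=(\kappa,0)$. Let $K$ be the inverse of $\omega$, so that $K'>0$ and $K''>0$ on $(0,\infty)$, and set $K_\pm(s)=K(\omega(\kappa)\pm s)$. A point $q$ lies on $\cC$ if and only if $|k_1\pm q|=K_\pm(s)$ for some $s$. By Heron's formula this means
\[
4\kappa q_1=K_+^2-K_-^2,\qquad
(4\kappa q_2)^2=\big((K_++K_-)^2-4\kappa^2\big)\big(4\kappa^2-(K_+-K_-)^2\big).
\]
Since $K(2\omega(\kappa))>2\kappa$, the increasing odd function $K_+-K_-$ reaches $2\kappa$ at some $s_*<\omega(\kappa)$. The second equation forces $|s|\leq s_*$. On $[-s_*,s_*]$ its right-hand side is $s^2(s_*^2-s^2)$ times a positive analytic function, because $K''>0$.

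Set $s=s_*\sin\tau$, and take for $q_2$ the root that equals $\sin\tau\cos\tau$ times a positive analytic function. Since $dq_1/ds>0$, this is an immersion. The vectors $q'(0)$ and $q'(\pi)$ have opposite nonzero first components and equal nonzero second components. At $s=s_*$ we get $q=(\rho,0)$ with $\rho=(K_++K_-)/2>\kappa$.
\end{proof}

\subsection{Separation from the other resonances}

At order $\eps^2$, the pair $(\alpha,\beta)$ couples $e^\sigma_{n+q}$ to $e^{\sigma'}_{n'+q}$, where $n\in\Lambda^*$ and $n'=n+k_\alpha+k_\beta$. We call this coupling \emph{resonant at $q$} if
\begin{equation}\label{res}
\sigma'\omega(n'+q)=\sigma\omega(n+q)+\lambda_\alpha+\lambda_\beta .
\end{equation}
Let $\cJ=\{j\geq1:\ k_j=\pm k_1\}$. This set has one or two elements.

\begin{proposition}\label{p:sep}
For all but countably many $q\in\cC$, every resonant coupling is of one of the following types.
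\begin{enumerate}
\item[(i)] $\beta=-\alpha$, and the two modes are equal.
\item[(ii)] $\alpha=\beta=\pm j$ with $j\in\cJ$, and the two modes are $e^+_{k_j+q}$ and $e^-_{-k_j+q}$. The coupling goes from the first to the second if $\alpha=-j$, and in the other direction if $\alpha=j$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are countably many couplings. We fix one for which \eqref{res} holds at uncountably many $q\in\cC$ and show that it is of type (i) or (ii).

Suppose first that $n=n'$. If $\sigma=\sigma'$, then $k_\alpha+k_\beta=0$ and $\lambda_\alpha+\lambda_\beta=0$. Since the $k_j$ are distinct, $\beta=-\alpha$. If $\sigma\neq\sigma'$, the analytic function $|n+q(\tau)|^2$ takes one value uncountably often, so it is constant. This is impossible, because $0$ and $\pm q_*$ are collinear.

Suppose now that $n\neq n'$. Let $f(\tau)$ be the difference of the two sides of \eqref{res} at $q(\tau)$. It is analytic outside the finite set $\Sigma$ where $q(\tau)\in\{-n,-n'\}$, so it vanishes on a component of the complement of $\Sigma$.

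Assume that $\Sigma$ is not empty. Then this component has an endpoint at which exactly one of $n+q$ and $n'+q$ vanishes. The corresponding term of $f$ has a one-sided derivative of modulus $\sqrt h\,|q'|$ there, which is infinite if $h=\infty$. The other term has a derivative of strictly smaller modulus. This is a contradiction. Hence $\Sigma$ is empty, $n$ and $n'$ are nonzero, and $f\equiv0$.

Differentiating at $\tau=0$ and $\tau=\pi$ gives $\sigma'\nabla\omega(n')=\sigma\nabla\omega(n)$. The map $\nabla\omega$ is odd and injective, so $\sigma'n'=\sigma n$. Thus $\sigma'=-\sigma$ and $n'=-n$. From $f(0)=0$ we get
\begin{equation}\label{sum}
\lambda_\alpha+\lambda_\beta=2\sigma'\omega(n),
\end{equation}
and so $|n|\leq\kappa$. At $q=q_*$ we then have
\begin{align*}
2\omega(n)=\omega(n+q_*)+\omega(n-q_*)&\geq\omega(\rho+|n|)+\omega(\rho-|n|)\\
&\geq\omega(\rho+\kappa)+\omega(\rho-\kappa)=2\omega(\kappa)\geq2\omega(n).
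\end{align*}
The first inequality uses the strict concavity of $y\mapsto\omega(\sqrt y)$, and the second uses the concavity of $\omega$. Equality throughout forces $n=\pm k_1$. By \eqref{sum}, $\alpha$ and $\beta$ both have sign $\sigma'$, and $|k_\alpha|=|k_\beta|=\kappa$. Since $k_\alpha+k_\beta=2n'$ has length $2\kappa$, we conclude that $k_\alpha=k_\beta=n'$ and $\alpha=\beta$. This is type (ii).
\end{proof}

\section{Instability index}\label{s:index}

\subsection{Definition of the index}

Let $e$ be a mode of the fiber, with frequency $\lambda$. For a mode $e'$ with wave vector in $\Lambda^*$ and frequency $\lambda'$, set
\[
f_1[e']=\big(-i(\lambda+\lambda')-L_0\big)^{-1}L_1[e']e .
\]
By Lemma~\ref{l:three}, $f_1$ extends to a linear map that is bounded with a fixed loss of derivatives. Set
\begin{equation}\label{g}
g_{\alpha\beta}(e)=L_2[e_\alpha,e_\beta]e+L_1[e_\alpha]f_1[e_\beta].
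\end{equation}

\begin{definition}
For $q\in\cC\setminus\Lambda^*$, the index $\Gamma(q)$ is the coordinate of $g_{-1,-1}(e^+_{k_1+q})$ on $e^-_{-k_1+q}$, computed at depth $h$.
\end{definition}

\subsection{Non-vanishing of the index}

\begin{proposition}\label{p:index}
The index is nonzero at uncountably many points of $\cC$.
\end{proposition}

\begin{proof}
The index involves only the mode $e_{-1}$, so we may compute it for the Stokes wave with wave vector $k_1$. Let $L^{[1]}$ and $L^{[2]}$ be the first two Taylor coefficients, in the amplitude, of the operator \eqref{lin} for this wave. For some $b\neq0$, the band $-k_1$ of $L^{[1]}$ is $bL_1[e_{-1}]$ and the band $-2k_1$ of $L^{[2]}$ is $b^2L_2[e_{-1},e_{-1}]$.

\emph{Finite depth.} Pass to the frame of the wave and scale the depth to $1$. Then \eqref{g} becomes the expression
\[
(L^{[2]})^1_{-2}+(L^{[1]})^0_{-1}\,A_0\,(L^{[1]})^1_{-1}
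\]
of \cite[Proposition 4.5]{JRSY}, where $A_0$ is the unperturbed resolvent on the intermediate harmonic. So on the arc $q=(\xi_+(\ell),\ell)$ of $\cC$ studied there, $\Gamma(q)$ is a nonzero multiple of their index $\Gamma_\ell$. They prove that $\ell\mapsto\Gamma_\ell$ extends analytically to $\ell=0$ and that, for every $\kappa h>0$, its value and its second derivative at $0$ do not both vanish \cite[Corollary 4.6 and Proposition 4.13]{JRSY}. Hence $\Gamma_\ell\neq0$ for all small $\ell\neq0$.

\emph{Infinite depth.} Scale so that $k_1=(1,0)$, and let $\theta$ be the phase. Up to $O(\eps^3)$, the Stokes wave has velocity potential $\eps e^z\sin\theta$, and
\begin{gather*}
\eta=\eps\cos\theta+\tfrac12\eps^2\cos2\theta,\qquad V=(\eps\cos\theta+\eps^2\cos^2\theta,\,0),\\
a=1-\eps\cos\theta-\eps^2\cos2\theta+\eps^2\cos^2\theta .
\end{gather*}
So the harmonics $-1$ and $-2$ of $(\eta,V_1,a)$ are $\frac\eps2(1,1,-1)$ and $\frac{\eps^2}4(1,1,-1)$. By \cite{CS}, the linear and quadratic parts of $G$ have entries
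\[
(k\cdot k'-|k||k'|)\,\hat\eta\qquad\text{and}\qquad-\tfrac12|k||k''|\big(|k|+|k''|-2|k'|\big)\,\hat\eta\,\hat\eta,
\]
where in the second expression $k'$ is the intermediate wave vector.

Take $k=k_1+q$, $k'=q$ and $k''=-k_1+q$, and let $q\to0$ on $\cC$. The second-order entry of $G$ tends to $-\frac12-\frac14$. The first term of \eqref{g}, applied to $(i\omega(k),1)$, therefore tends to
\[
\big(-\tfrac14-\tfrac34,\ \tfrac i4-\tfrac i4\big)=(-1,0).
\]
For the second term, $L^{[1]}$ maps $(i\omega(k),1)$ to a vector of size $O(|q|)$ at wave vector $q$. With $s=\omega(k)-1=O(|q|)$, the resolvent is
\[
\frac1{|q|-s^2}\begin{pmatrix}-is&|q|\\-1&-is\end{pmatrix}.
\]
It produces a vector of the form $(O(|q|),O(1))$, which $L^{[1]}$ maps to $O(|q|)$. So the second term tends to $0$. In the basis $(i,1),(-i,1)$, the second coordinate of $(-1,0)$ is $-i/2$. Hence $\Gamma(q)\neq0$ for small nonzero $q\in\cC$.
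\end{proof}

From now on we fix $q_0\in\cC$ such that $2q_0\notin\Lambda^*$, $\Gamma(q_0)\neq0$, and the conclusion of Proposition~\ref{p:sep} holds. The word ``resonant'' refers to $q_0$ and to the depth $h$. We set
\[
\gamma_0=\tfrac12|A_1|^2|\Gamma(q_0)|>0 .
\]

\subsection{The reduced system}

For $j\in\cJ$, define the detuning
\[
\Delta_j=\eps^{-2}\big(\omega(k_1+q)+\omega(k_1-q)-2\nu_j\big).
\]
By Lemma~\ref{l:Y}, $\Delta_j-\Delta_1=O(1)$. In the rest of the paper $q\to q_0$ as $\eps\to0$, with $\Delta_1$ bounded. All estimates are uniform under these conditions.

\begin{proposition}\label{p:reduced}
For $j\in\cJ$ there are real numbers $d_j^\pm$ and a complex number $m_j$, independent of $\eps$ and $q$, with $|m_1|=2\gamma_0$ and with the following property. There are time-dependent linear maps $u\mapsto z_j\in\C^2$, uniformly bounded on $H^{-1}\times H^{-1}$, such that every solution of \eqref{lin} in the fiber $q$ satisfies
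\begin{equation}\label{red}
z_j'=\eps^2M_jz_j+o(\eps^2)\|u\|_{\cE},\qquad
M_j=\begin{pmatrix}id_j^+&\overline{m_j}\\m_j&id_j^-+i\Delta_j\end{pmatrix}.
\end{equation}
Up to an error $O(\eps)\|u\|_\cE$, the components of $z_j$ are the coordinates of $u$ on $e^+_{k_j+q}$ and $e^-_{-k_j+q}$, multiplied by unimodular factors equal to $1$ at $t=0$.
\end{proposition}

\begin{proof}
Let $e$ be one of these two modes and $\lambda$ its frequency. By \eqref{Y}, \eqref{taylor} and the definition of $f_1$,
\[
(L+i\lambda-\partial_t)\big(e+f_1[Y]\big)=\eps^2\sum_{\alpha,\beta}A_\alpha A_\beta e^{-i(\nu_\alpha+\nu_\beta)t}g_{\alpha\beta}(e)+o(\eps^2)
\]
in $H^3\times H^3$. The sum involves finitely many modes. Consider the component of one term along a mode of frequency $\lambda''$. If the coupling is not resonant, then $\lambda+\nu_\alpha+\nu_\beta-\lambda''$ has a nonzero limit. We remove the component by adding to $e+f_1[Y]$ the same component divided by $-i(\lambda+\nu_\alpha+\nu_\beta-\lambda'')$, at the cost of an error $O(\eps^3)$.

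Call $\tilde e=e+O(\eps)$ the corrected vector. By Proposition~\ref{p:sep}, two terms remain. One is a time-independent multiple of $e$. The other is a multiple of the partner mode, with a factor $e^{\pm2i\nu_jt}$. Their coefficients are continuous in $q$ and the depth, so we may replace them by their limits.

Let $\mathbf f$ be the row with entries
\[
f^+=e^{-i\omega(k_j+q)t}\,\tilde e^{\,+}_{k_j+q},\qquad f^-=e^{-i(\omega(k_j+q)-2\nu_j)t}\,\tilde e^{\,-}_{-k_j+q}.
\]
We have shown that
\[
(L-\partial_t)\mathbf f=\eps^2\,\mathbf fM+o(\eps^2),\qquad M=\begin{pmatrix}p^+&m'\\m&p^-+i\Delta_j\end{pmatrix},
\]
for constants $p^\pm,m,m'$ that do not depend on $\eps$ or $q$. When $j=1$, $m=\overline{A_1}^{\,2}\Gamma(q_0)$.

Let $J=\operatorname{diag}(1,-1)$. The Gram matrix $H=\fs(\mathbf f,\mathbf f)$ equals $J+O(\eps)$. Since $L$ is $\fs$-skew,
\[
H'=-\eps^2(M^*J+JM)+o(\eps^2).
\]
Integrating over $[0,\eps^{-2}]$ gives $M^*J+JM=o(1)$. The left-hand side does not depend on $\Delta_j$, $\eps$ or $q$, so it vanishes. Thus $p^\pm$ are imaginary and $m'=\overline m$.

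Finally set $z_j=J\,\fs(\mathbf f,u)$. Then $z_j'=-\eps^2JM^*Jz_j+o(\eps^2)\|u\|_\cE$, and $-JM^*J=M$.
\end{proof}

We write $z=(z_j)_{j\in\cJ}$.

\section{Wave action}\label{s:action}

The error in \eqref{red} involves the whole solution. It is controlled by the following estimate.

\begin{proposition}\label{p:action}
There is a time-dependent quadratic form $N$, uniformly equivalent to $\|u\|_\cE^2$, such that every solution of \eqref{lin} in the fiber $q$ satisfies
\begin{equation}\label{N}
|N'|\leq C\eps^2|z|^2+o(\eps^2)N .
\end{equation}
\end{proposition}

\subsection{A Riccati equation}

The graph $\{\zeta=Z\phi\}$ of a time-dependent operator $Z$ is invariant under \eqref{lin} when
\[
\cR(Z):=\delta Z-ZaZ-G
\]
vanishes. At $U=0$ a solution is $Z=i\omega$, whose graph is spanned by the modes $e_k^+$. Approximate solutions give almost conserved quantities.

\begin{lemma}\label{l:identity}
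Assume that $Z=i\omega+O(\eps)$ in $\cB^{1/2}$ and that $Z$ is $C^1$ in time in $\cB^{1/2}$. Set $I=(Z-Z^*)/2i$ and
\[
\chi_-=I^{-1}(\zeta-Z\phi),\quad\chi_+=I^{-1}(\zeta-Z^*\phi),\quad N=\la\chi_+,I\chi_+\ra+\la\chi_-,I\chi_-\ra .
\]
Then $N\approx\|\chi_+\|_{H^{1/4}}^2+\|\chi_-\|_{H^{1/4}}^2\approx\|u\|_\cE^2$, and along smooth solutions of \eqref{lin}
\[
N'=-2\Im\la\chi_-,\cR(Z)\chi_+\ra .
\]
\end{lemma}

\begin{proof}
Since $I=\omega+O(\eps)$ in $\cB^{1/2}$, the operator $I$ is positive and invertible. The equivalences are clear for $Z=i\omega$ and persist for small $\eps$.

Write $\cR=\cR(Z)$, $W=T^*+Za$ and $N_\pm=\la\chi_\pm,I\chi_\pm\ra$. From \eqref{lin} and the definition of $\cR$,
\[
\partial_t(I\chi_-)=WI\chi_--\cR\phi,\qquad\partial_tI=WI+IW^*+\frac{\cR-\cR^*}{2i}.
\]
Therefore
\[
N_-'=2\Re\la\chi_-,\partial_t(I\chi_-)\ra-\la\chi_-,(\partial_tI)\chi_-\ra
=-2\Re\la\chi_-,\cR\phi\ra-\Im\la\chi_-,\cR\chi_-\ra .
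\]
Since $\phi=(\chi_+-\chi_-)/2i$, this equals $-\Im\la\chi_-,\cR\chi_+\ra$. Finally $N_+-N_-=2\fs(u,u)$ is conserved, so $N'=2N_-'$.
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{l:wkb}
There is a map $Z^\flat$ of order $1/2$, with $Z^\flat[0]=i\omega$, such that $\cR(Z^\flat)$ is of order $-1$ and vanishes at $U=0$.
\end{lemma}

\begin{proof}
By (B2), (B3) and the implicit function theorem in $\cB_r^{1/2}$, $r\geq1$, the equation $Z_0aZ_0+G=0$ has a unique solution near $i\omega$. By uniqueness it is covariant and does not depend on $r$, so it is of order $1/2$. Set
\[
\cS X=Z_0aX+XaZ_0 .
\]
For every $m$ and $r$, (B2) and (B3) show that $\cS$ is an isomorphism from $\cB^m_r$ onto $\cB_r^{m+1/2}$ when $U$ is small enough.

By \eqref{leibniz}, $\cS\,\delta Z_0=-\delta G-Z_0(\delta a)Z_0$. The right-hand side is of order $1$, by Lemma~\ref{l:G}. A priori $\delta Z_0$ is of order $3/2$, but $\cS$ is injective in that class, so $\delta Z_0$ is in fact of order $1/2$. Applying $\delta$ repeatedly shows that $Z_0$ is regular of order $1/2$. The same argument shows that $\cS^{-1}$ sends regular maps of order $m$ to regular maps of order $m-1/2$.

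Suppose now that $Z-Z_0$ is regular of order $0$ and that $\cR(Z)$ is regular of order $m\leq1/2$. With $X=\cS^{-1}\cR(Z)$,
\[
\cR(Z+X)=\delta X-(Z-Z_0)aX-Xa(Z-Z_0)-XaX
\]
is regular of order $m-1/2$. We start from $\cR(Z_0)=\delta Z_0$ and apply this step three times. All remainders and corrections vanish at $U=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:action}}

We correct $Z^\flat$ twice, using the identity
\begin{equation}\label{corr}
\cR(Z+X)=\cR(Z)+\partial_tX-i(\omega X+X\omega)+E,
\end{equation}
where
\[
E=-T^*X-XT-(Za-i\omega)X-X(aZ-i\omega)-XaX .
\]
If $Z=i\omega+O(\eps)$ in $\cB^{1/2}$ and $X=O(\eps)$ has nonpositive order, then $E$ has one more order than $X$ and one more power of $\eps$.

\emph{First correction.} By \eqref{taylor}, $\cR(Z^\flat)=R_1[Y]+R_2[Y,Y]+O(\eps^3)$ in $\cB^{-1}$. For a mode $e'$ with wave vector $n\in\Lambda^*$ and frequency $\lambda'$, set
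\[
X_1[e'](k+n,k)=\frac{R_1[e'](k+n,k)}{i\big(\lambda'+\omega(k)+\omega(k+n)\big)} .
\]
The denominators are bounded below by Lemma~\ref{l:three}, so $X_1[Y]=O(\eps)$ in $\cB^{-1}$. By \eqref{Y} and \eqref{corr}, the terms linear in $Y$ cancel:
\[
\cR(Z^\flat+X_1[Y])=\widetilde R_2[Y,Y]+O(\eps^3)\quad\text{in }\cB^0,
\]
for a bounded, covariant bilinear map $\widetilde R_2$. By \eqref{Y} again, the right-hand side is
\[
\eps^2\sum_{\alpha,\beta}e^{-i(\nu_\alpha+\nu_\beta)t}R_{\alpha\beta}+o(\eps^2)\quad\text{in }\cB^0 ,
\]
where $R_{\alpha\beta}$ is bounded in $\cB^0$ and has only the band $k_\alpha+k_\beta$.

\emph{Second correction.} To the entry $(k',k)$ of $R_{\alpha\beta}$ we attach the divisor
\[
D=\nu_\alpha+\nu_\beta+\omega(k)+\omega(k').
\]
It tends to zero exactly when the coupling from $e_k^+$ to $e_{k'}^-$ is resonant. By Proposition~\ref{p:sep}, this happens only for $(k',k)=(-k_j+q,\,k_j+q)$ with $j\in\cJ$. For all other entries $|D|\gtrsim w(k',k)^{1/2}$. Indeed this is clear for large $k$, and each of the finitely many remaining divisors has a nonzero limit.

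Let $X_2$ be the sum over the non-resonant entries of $e^{-i(\nu_\alpha+\nu_\beta)t}R_{\alpha\beta}(k',k)/(iD)$. It is bounded in $\cB^{-1/2}$. Set $Z=Z^\flat+X_1[Y]+\eps^2X_2$. By \eqref{corr},
\[
\cR(Z)=\eps^2R_{\rm res}(t)+o(\eps^2)\quad\text{in }\cB^{1/2},
\]
where $R_{\rm res}$ is bounded and has only the entries $(-k_j+q,\,k_j+q)$, $j\in\cJ$.

\emph{Conclusion.} We apply Lemma~\ref{l:identity} to $Z$. Elements of $\cB^{1/2}$ are bounded forms on $H^{1/4}$, so the remainder contributes $o(\eps^2)N$. Up to $O(\eps)\|u\|_\cE$, the Fourier coefficient of $\chi_\pm$ at $k$ is $\pm2i/\sqrt{2\omega(k)}$ times the coordinate of $u$ on $e_k^\pm$. By Proposition~\ref{p:reduced},
\[
|\la\chi_-,R_{\rm res}\chi_+\ra|\lesssim|z|^2+\eps^2N .
\]
This proves \eqref{N} for smooth solutions. Since $|z|^2\lesssim N$, the flow extends continuously to $\cE$, and \eqref{red} and \eqref{N} persist there. \qed

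\section{Exponential growth}\label{s:end}

\begin{theorem}\label{th:final}
Let $(U_\eps)$ be a multi-mode family. There are positive constants $\gamma_0,c,C,\eps_0$ such that, for every $\eps<\eps_0$, there is a ball $Q_\eps\subset\R^2$ of radius $\eps^3$ with the following properties.
\begin{enumerate}
\item[(a)] For each $q\in Q_\eps$, equation \eqref{lin} has a solution whose initial datum is a nonzero combination of $e^+_{k_1+q}$ and $e^-_{-k_1+q}$ and which satisfies
\begin{equation}\label{growth}
\|u(t)\|_{H^{-1}\times H^{-1}}\geq c\,e^{\gamma_0\eps^2t}\,\|u(0)\|_{L^2\times H^{1/2}}\qquad\text{for all }t\geq0 .
\end{equation}
Every solution in this fiber satisfies $\|u(t)\|_\cE\leq Ce^{C\eps^2t}\|u(0)\|_\cE$.
\item[(b)] Equation \eqref{lin} has a nonzero real solution on $\R^2$, with initial datum in the Schwartz class, that satisfies \eqref{growth}.
\end{enumerate}
\end{theorem}

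\begin{proof}
\emph{Choice of the fibers.} The gradient of $q\mapsto\omega(k_1+q)+\omega(k_1-q)$ does not vanish at $q_0$, because $\nabla\omega$ is injective. Since $h_\eps\to h$ and $\nu_1\to\omega(\kappa)$, there are points $q_\eps\to q_0$ at which $\Delta_1=d_1^+-d_1^-$. Let $Q_\eps$ be the ball of radius $\eps^3$ centered at $q_\eps$. Uniformly on $Q_\eps$,
\[
M_1\longrightarrow id_1^+\,\mathrm{Id}+\begin{pmatrix}0&\overline{m_1}\\m_1&0\end{pmatrix}.
\]
The limit has an eigenvalue with real part $|m_1|=2\gamma_0$. Let $v\in\C^2$ be a corresponding unit eigenvector.

It suffices to show that every sequence $\eps\to0$ has a subsequence along which (a) holds, with this $v$ and $\gamma_0$ and some $c>0$. We may therefore assume that $\bigoplus_{j\in\cJ}M_j$ converges to a matrix $\mathbf M$, uniformly on $Q_\eps$.

\emph{A Chetaev function.} Choose $\gamma\in[\gamma_0,2\gamma_0)$ that is not the real part of an eigenvalue of $\mathbf M$. We solve Lyapunov's equation separately on the stable and unstable subspaces of $\mathbf M-\gamma$. This gives a Hermitian matrix $S$, positive on the unstable subspace, such that
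\[
S(\mathbf M-\gamma)+(\mathbf M-\gamma)^*S\geq\mathrm{Id}.
\]
For a large constant $K$, independent of $\eps$, set
\[
\cF=K\la z,Sz\ra-N .
\]
By \eqref{red} and \eqref{N},
\[
\cF'\geq2\gamma\eps^2\cF+(K-C)\eps^2|z|^2+\big(2\gamma-o(1)\big)\eps^2N .
\]
If $K\geq C$ and $\eps$ is small, then $\cF'\geq2\gamma\eps^2\cF$.

Take $u(0)=v_1e^+_{k_1+q}+v_2e^-_{-k_1+q}$. Then $z(0)$ is $O(\eps)$-close to an unstable eigenvector of $\mathbf M-\gamma$, and $N(0)=O(1)$. Increasing $K$, we get $\cF(0)\geq1$. Hence
\[
K\|S\|\,|z(t)|^2\geq\cF(t)\geq e^{2\gamma\eps^2t}\qquad\text{for all }t\geq0 .
\]
Since $|z|\lesssim\|u\|_{H^{-1}\times H^{-1}}$, this proves \eqref{growth}. The upper bound follows from \eqref{N} and $|z|^2\lesssim N$.

\emph{Localized perturbations.} Integrate these solutions in $q$ against a nonzero smooth function supported in $Q_\eps$, and take the real part. The initial datum is in the Schwartz class. Since $2q_0\notin\Lambda^*$, the balls $Q_\eps$ and $-Q_\eps$ are disjoint modulo $\Lambda^*$. Parseval's identity for the Bloch transform then gives (b), after decreasing $c$.
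\end{proof}

\begin{remark}
The result is uniform over families with fixed $k_1,\dots,k_d$ whose depth varies in a compact subset of $(0,\infty)$ and whose amplitudes $(A_j)$ vary on a sphere. Indeed, from a sequence of counterexamples one extracts a subsequence along which these parameters converge. Discarding the modes whose amplitude tends to zero gives a multi-mode family.
\end{remark}

\begin{corollary}\label{c:floquet}
Let $\eps$ be small and $q\in Q_\eps$.
\begin{enumerate}
\item[(a)] Suppose that $U_\eps(t+t_0,x+y)=U_\eps(t,x)$ for some $t_0>0$ and $y\in\R^2$, as is the case for a time-periodic standing wave. Then the monodromy operator $\Pi:u(0)\mapsto u(t_0,\cdot+y)$ on $\cE$ has an isolated eigenvalue of finite multiplicity with modulus at least $e^{\gamma_0\eps^2t_0}$.
\item[(b)] Suppose that $U_\eps$ is a traveling wave, for instance a short-crested wave. Then, in the moving frame, the linearized operator on $\cE$ has an eigenvalue with real part at least $\gamma_0\eps^2$.
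\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{growth}, the spectral radius of $\Pi$ is at least $e^{\gamma_0\eps^2t_0}$. By \eqref{N}, for small $\eps$,
\[
N(t)\leq e^{\gamma_0\eps^2t}\Big(N(0)+C\eps^2\int_0^t|z|^2\Big).
\]
For fixed $t$, the map $u(0)\mapsto z$ is compact from $\cE$ to $C([0,t])$, by \eqref{red} and the Arzel\`a--Ascoli theorem. So the essential norm of $\Pi^j$ is at most $Ce^{\gamma_0\eps^2jt_0/2}$ for all $j$. The essential spectral radius is therefore at most $e^{\gamma_0\eps^2t_0/2}$, which proves (a).

For (b), apply (a) with $t_0=1$ and $y$ equal to the velocity of the wave. In the moving frame the flow is a semigroup that commutes with $\Pi$. It preserves the finite-dimensional eigenspace given by (a), and on that space its generator has the required eigenvalue.
\end{proof}

\end{document}
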